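\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\dbar}{\bar\partial}
\newcommand{\hor}{\mathrm{hor}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\title[The conjecture $C^+_{n,m}$ over arbitrary compact bases]{On the Iitaka--Viehweg Conjecture $C^+_{n,m}$\\ over Arbitrary Compact Complex Bases}
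\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:X\to Y$ be a fibre space between compact complex manifolds, neither of which is assumed to be K\"ahler. We prove the klt version of the Iitaka conjecture $C_{n,m}$, together with Viehweg's refinement $C^+_{n,m}$, when the general fibres carry a flat K\"ahler class or are Moishezon. In particular $C^+_{n,m}$ holds for all compact K\"ahler klt pairs. We also obtain log canonical and geometric orbifold versions of $C_{n,m}$ over arbitrary compact bases. The recently announced existence of good minimal models is used for the fibres.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A \emph{fibre space} is a proper surjective holomorphic map with connected fibres. For a fibre space $f:X\to Y$ of projective manifolds with very general fibre $F$, Iitaka's conjecture $C_{n,m}$ is the inequality
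\[
\kappa(X)\geqslant\kappa(F)+\kappa(Y).
\]
When $\kappa(Y)\geqslant0$, Viehweg's conjecture $C^+_{n,m}$ \cite{Vie83} replaces $\kappa(Y)$ by $\max\{\kappa(Y),\Var(f)\}$, where $\Var(f)$ counts the birational moduli of the fibres. There are versions for pairs and for Campana's geometric orbifolds \cite{Cam04}.

In the projective setting, Kawamata \cite{Kaw85} derived $C^+_{n,m}$ from the existence of a good minimal model of $F$; see \cite{KP17,Has20} for pairs. For compact K\"ahler klt pairs, Wang \cite{Wan21} proved $C_{n,m}$ when $Y$ is a torus or when some pluricanonical direct image has big determinant, extending \cite{CP17} and \cite{Vie83}. Recent preprints go much further. The orbifold version of $C_{n,m}$ for manifolds in Fujiki's class $\mathcal C$ is proved in \cite{OAIa}, and the logarithmic $C^+_{n,m}$ for projective morphisms of quasi-projective varieties in \cite{OAIb}. Good minimal models of compact K\"ahler pairs are constructed in \cite{OAIc,HL26}.

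These statements leave two questions open. The first is $C^+_{n,m}$ for non-algebraic fibres. The second is what remains true outside the class $\mathcal C$. There $C_{n,m}$ can fail, even for torus bundles over a curve \cite[Remark 15.3]{Uen75}. The positive results that we know concern special situations, such as bundles with Moishezon fibre \cite{NU73}, or fibres of dimension one and threefolds \cite{Uen87}. This article treats both questions.

We need some definitions. As in \cite{Wan21}, $f$ is a \emph{K\"ahler fibre space} if $X$ is K\"ahler locally over $Y$. We call $f$ \emph{polarized} if it is a smooth K\"ahler fibre space over a dense Zariski open subset $Y^0$, and some $\omega\in H^0(Y^0,R^2f_*\R)$ is a K\"ahler class on the fibres over a non-empty open subset of $Y^0$. This holds if $X$ is K\"ahler or if $f$ is projective. It imposes nothing on $Y$ or on the singular fibres.

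Let $\Delta$ be an effective $\Q$-divisor on $X$, with horizontal part $\Delta^\hor$. Two fibres $(X_y,\Delta_y)$ and $(X_{y'},\Delta_{y'})$ are \emph{equivalent} if a bimeromorphic map between them identifies their log pluricanonical forms in all sufficiently divisible degrees. For $\Delta=0$ this only says that they are bimeromorphic. Consider a generically finite surjection $Y_1\to Y$ from a compact manifold and a fibre space $Y_1\to H$, such that the fibres of $(X,\Delta)$ over very general points of a very general fibre of $Y_1\to H$ are equivalent to one another. The least possible value of $\dim H$ is the \emph{variation} $\Var(f,\Delta)$.

Finally, $K_f$ is the dual of the determinant of $\ker df\subset T_X$. It differs from $K_{X/Y}$ by an effective divisor: $K_{X/Y}=K_f+R_f$.

\begin{mainthm}[Main Theorem]\label{A}
Let $f:X\to Y$ be a fibre space between compact complex manifolds, with very general fibre $F$. Let $\Delta$ be an effective $\Q$-divisor on $X$ such that $(F,\Delta_F)$ is klt. Suppose that, possibly after a modification of $X$, one of the following holds:
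\begin{itemize}
\item[\rm(P)] $f$ is polarized;
\item[\rm(M)] the general fibre of $f$ is Moishezon.
\end{itemize}
Then for every $\Q$-line bundle $N$ on $Y$ with $\kappa(Y,N)\geqslant0$,
\[
\kappa(X,K_f+\Delta^\hor+f^*N)\geqslant\kappa(F,K_F+\Delta_F)+\max\{\kappa(Y,N),\Var(f,\Delta)\}.
\]
In particular, if $\kappa(Y)\geqslant0$, then
\[
\kappa(X,K_X+\Delta)\geqslant\kappa(F,K_F+\Delta_F)+\max\{\kappa(Y),\Var(f,\Delta)\}.
\]
\end{mainthm}

For $X$ K\"ahler, this removes both hypotheses from the Main Theorem of \cite{Wan21} and adds the variation. To our knowledge the variation term is new for non-algebraic K\"ahler manifolds, and outside the class $\mathcal C$ the theorem is new even without it.

If the variation is omitted, only the Iitaka fibres of $F$ need to satisfy (P) or (M), and log canonical (lc) pairs can be treated.

\begin{mainthm}\label{B}
Let $f:X\to Y$ be a fibre space between compact complex manifolds. Let $\Delta$ be an effective $\Q$-divisor such that $(F,\Delta_F)$ is lc and $\kappa(F,K_F+\Delta_F)\geqslant0$. If $(F,\Delta_F)$ is not klt, assume that $f$ is a K\"ahler fibre space. Suppose that a smooth model $g:X'\to Z$ of the Iitaka fibration of $K_X+\Delta$ relative to $Y$ satisfies {\rm(P)} or {\rm(M)}. Then for every $\Q$-line bundle $N$ on $Y$,
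\[
\kappa(X,K_f+\Delta^\hor+f^*N)\geqslant\kappa(F,K_F+\Delta_F)+\kappa(Y,N).
\]
\end{mainthm}

For instance, $C_{n,m}$ holds for every fibre space of compact complex manifolds with $\kappa(F)\geqslant\dim F-1$. Both theorems have geometric orbifold versions (Theorem \ref{orb}). In \S\ref{s:last} we see that ``Moishezon'' cannot be replaced by ``K\"ahler'' in (M), and that the variation term fails for lc pairs. We do not know whether the lc case of Theorem \ref{B} needs the assumption that $f$ is a K\"ahler fibre space.

The proofs use the existence of good minimal models, stated in Theorem \ref{GM}. This is the only input from the preprints of 2026. It is applied to fibres, and never to $X$ or $Y$.

The strategy is to factor $f$ through the relative Iitaka fibration, $X'\to Z\to Y$, and to replace the moduli part of $X'\to Z$ by a boundary on $Z$. This plan goes back to \cite{Kaw85,FM00,Amb05}, and the factorization is also used in \cite{OAIa}. Our bases need not carry any meromorphic function, so each of the two maps has to be shown to come from a projective variety. For the first we use the period map, in the spirit of Sommese \cite{Som78}, and its definability \cite{BKT20}. For the second we use a Hilbert scheme and the moduli space of stable pairs. The following local statement provides the Torelli property of the period map, and also controls the variation.

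\begin{mainthm}\label{C}
Let $f:X\to T$ be a fibre space between complex manifolds such that, locally over $T$, some modification of $X$ is K\"ahler. Let $\Delta$ be an effective $\Q$-divisor that is klt on the general fibre. Let $m\geqslant2$ be such that $m\Delta$ is integral, and let $s_0,\dots,s_r\in H^0(X,m(K_{X/T}+\Delta))$. Suppose that for very general $t$:
\begin{itemize}
\item[\rm(a)] the $s_i|_{X_t}$ form a basis of $H^0(X_t,m(K_{X_t}+\Delta_t))$ and generate the algebra $\bigoplus_{j\geqslant0} H^0(X_t,jm(K_{X_t}+\Delta_t))$;
\item[\rm(b)] the numbers $\int_{X_t}s_i\bar s_j\big/\big(\sum_k|s_k|^2\big)^{1-1/m}$ do not depend on $t$.
\end{itemize}
Then for any two very general points $t,t'$ there are a bimeromorphic map $\psi:X_t\dashrightarrow X_{t'}$ and $c\in\C^*$ with $\psi^*s_i=c\,s_i$ for all $i$.
\end{mainthm}

For log Calabi--Yau fibres, a statement of this kind is due to Cao, Guenancia and P\u aun \cite{CGP}. We obtain vector fields from the equality case of Berndtsson's curvature formula, as in \cite{Ber09,Ber11}. We then show that they have poles only on the fixed divisor, and extend their flows by Ivashkovich's theorem \cite{Iva92}. No relative minimal model is needed.

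Section \ref{s:prelim} contains preliminaries, and Theorem \ref{C} is proved in \S\ref{s:rigid}. Sections \ref{s:moduli} and \ref{s:proj} treat the two maps of the factorization. Theorems \ref{A} and \ref{B} are proved in \S\ref{s:main}. The orbifold version and the examples are in \S\ref{s:last}.

\section{Preliminary Results}\label{s:prelim}

\subsection{Conventions and the Two Hypotheses}\label{ss:conv}
Manifolds are connected. \emph{General} means outside a proper analytic subset. \emph{Very general} means outside a countable union of locally closed analytic subsets of positive codimension; the complement of such a union in a manifold is connected. We write $\Gamma=\Gamma^+-\Gamma^-$ for the positive and negative parts of a divisor, and snc for simple normal crossing.

We freely use resolution of singularities, and Hironaka's flattening theorem and Chow lemma \cite{Hir75}. The modifications that we construct are taken projective. By flattening, a fibre space $X\to Y$ of compact spaces has a model $X'\to Y'$ on which the strict transform of each prime divisor of $X$ maps onto $Y'$ or onto a divisor. This property persists on higher models.

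Given a modification $\mu:X'\to X$, write $K_{X'}+\tilde\Delta=\mu^*(K_X+\Delta)$ and give $X'$ the boundary $\tilde\Delta^+$. This preserves the klt or lc property of the general fibre, its log pluricanonical forms, and the variation.

\begin{lem}\label{hyp}
Let $f:X\to Y$ satisfy {\rm(P)}, resp. {\rm(M)}, over a dense Zariski open subset $Y^0$ over which it is smooth.
\begin{itemize}
\item[\rm(a)] The same condition holds for the composition of $f$ with a projective modification, for a fibre space $g$ such that $f=h\circ g$, and for the Stein factorization of the restriction of $f$ to a submanifold dominating $Y$.
\item[\rm(b)] If $T\subset Y^0$ is a locally closed submanifold, then locally over $T$ the manifold $f^{-1}(T)$ has a K\"ahler modification.
\end{itemize}
\end{lem}

\begin{proof}
(a) Modifications and submanifolds of Moishezon manifolds are Moishezon. For (P), use $\mu^*\omega+\varepsilon c_1(A)$ with $A$ relatively ample in the first case, and restrict $\omega$ in the other two.

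(b) This is clear under (P). Under (M) we may assume that $Y=T$ is a ball. Moishezon manifolds have a Hodge decomposition, so $R^2f_*\cO_X$ is locally free and commutes with base change. The image of a class $c\in H^2(X,\mathbb Z)$ in $H^2(X,\cO_X)=H^0(T,R^2f_*\cO_X)$ either vanishes only on a proper analytic subset, or is zero. In the second case choose a line bundle $L_c$ of class $c$.

Take $t$ outside all these subsets and outside the jump loci of all $h^0(X_t,kL_c)$. The class $c$ of a big line bundle on $X_t$ is of the second kind. Bigness is a numerical property, so $L_c$ is big on $X_t$. By the choice of $t$, the map $X\dashrightarrow\PP(f_*\cO(kL_c))$ is bimeromorphic onto its image for some $k$. After shrinking $T$, a modification of $X$ is thus projective over $T$, hence K\"ahler.
\end{proof}

\subsection{Relative Pluricanonical Forms}
Let $f:X\dashrightarrow Y$ be a dominant meromorphic map of normal compact varieties. A \emph{relative $m$-form} is a meromorphic section of $mK_{X/Y}$; this notion does not depend on the models. At a general point of a prime divisor $W\subset X$, the sheaf $\ker df$ is a subbundle of $T_X$. For a relative $m$-form $s$, let $v_W(s)$ be the order along $W$ of the value of $s$ on a frame of this subbundle. This is the order of $s$ as a section of $mK_f$. We write $\ord_W s$ for its order as a section of $mK_{X/Y}$.

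If $W$ dominates $Y$, the two orders agree. If $W$ maps onto a divisor with multiplicity $b$, then
\begin{equation}\label{vord}
v_W(s)=\ord_Ws-m(b-1).
\end{equation}

\begin{lem}\label{add}
Let $X\overset{g}{\dashrightarrow}Z\overset{h}{\dashrightarrow}Y$ be dominant. Suppose that $W$ maps with multiplicity $b$ onto a prime divisor $P\subset Z$ that does not dominate $Y$. If $e$ and $u$ are relative $m$-forms for $g$ and $h$, then
\[
v_W(e\cdot g^*u)=v_W(e)+b\,v_P(u).
\]
In particular $v_W(g^*u)=b\,v_P(u)$ if $g$ is generically finite.
\end{lem}

\begin{proof}
Near a general point of $W$ write $g(w,x,x')=(z,x)$ with $z=w^b$. The divisor $P$ is a component of the zero set of a function pulled back from $Y$. A frame of $\ker dh$ is therefore tangent to $P$, of the form $a_iz\partial_z+\sum c_{ij}\partial_{x_j}$. The lifts $(a_i/b)w\partial_w+\sum c_{ij}\partial_{x_j}$ are independent along $W$. Together with the $\partial_{x'}$ they form a frame of $\ker d(h\circ g)$.
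\end{proof}

\subsection{Minimal Models and an Extension Lemma}
The next statement is contained in \cite[Theorem 1.1]{HL26}. The standing assumption of that paper is proved in \cite[Theorem 2.13]{OAIc}, using the projective case of \cite{OAIa}.

\begin{thm}\label{GM}
Let $G$ be a compact K\"ahler manifold, and $\Delta$ a $\Q$-divisor with snc support and coefficients in $[0,1]$, such that $\kappa(G,K_G+\Delta)\geqslant0$. Then there is a bimeromorphic map $G\dashrightarrow V$ to a normal compact space which extracts no divisor, such that $(V,\Delta_V)$ is dlt, $K_V+\Delta_V$ is semiample, and the two pairs have the same log pluricanonical forms.
\end{thm}

The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{hartogs}
Let $V$ be a normal compact variety, and $A\subset V$ an analytic subset of codimension $\geqslant2$ containing its singular locus. There are a compact set $K\subset V\setminus A$ and a non-empty open set $\Omega\subset K$, meeting every hypersurface of $V$, with the following property. Every holomorphic map from a neighbourhood of $K$ to a compact K\"ahler manifold $M$ agrees on $\Omega$ with a meromorphic map $V\dashrightarrow M$.
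\end{lem}

\section{Rigidity of Families with Flat Direct Image}\label{s:rigid}

In this section we prove Theorem \ref{C}. Its conclusion is an equivalence relation on $T$, and the very general points form a connected set. So it suffices to show that a very general point $t_0$ is related to all points close to it. This is local on $T$. Let $n$ be the dimension of the fibres. We may assume $n\geqslant1$, and we proceed in four steps.

\medskip\noindent\textbf{(A) An orbifold model.}
We modify $X$, remove an analytic subset from $T$, and shrink $T$. We may then assume that $X$ is K\"ahler, $f$ is smooth, $\Phi=[s_0:\dots:s_r]:X\to\PP^r$ is holomorphic, and
\[
\operatorname{div}(s_i)=\Phi^*\{x_i=0\}-m\Gamma,\qquad \Gamma=\sum\gamma_jD_j\leqslant\Delta=\sum\delta_jD_j.
\]
Here the $s_i$ are viewed as relative $m$-forms, $\delta_j<1$, and $D=\sum D_j=\Supp\Gamma\cup\Supp\Delta$ is relatively snc. The fixed divisor of the system is $m(\Delta-\Gamma)$.

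Let $\cX$ be the orbifold obtained by extracting an $m$-th root $\zeta_j$ of a local equation of each $D_j$. Fix a K\"ahler form $\omega$ on $\cX$. Stokes' formula, the K\"ahler identities and Hodge theory hold on its fibres \cite{Bai56}. Put
\[
E=\sum_j(m-1-m\gamma_j)\{\zeta_j=0\}\geqslant0,
\]
with canonical section $\nu$. Then $m(K_{\cX/T}-E)\simeq\Phi^*\cO(1)$ and $s_i=x_i\nu^m$. Equip $L=(m-1)(K_{\cX/T}-E)$ with the metric induced by the Fubini--Study metric. Its curvature is $i\Theta=\frac{m-1}m\Phi^*\omega_{FS}$.

Each linear form $x$ gives a section $\sigma_x=x\nu$ of $K_{\cX/T}+L=\Phi^*\cO(1)+E$. The fibrewise $L^2$ products of the $\sigma_{x_i}$ are the numbers in (b), so they are constant. A section of $K_{\cX_t}+L$ is a section of $\Phi^*\cO(1)$ on $X_t$ with poles along $D_j$ of order at most $\lceil-\gamma_j\rceil\leqslant m(\delta_j-\gamma_j)$. By (a), the $\sigma_x$ are therefore all the sections of $K_{\cX_t}+L$ for very general $t$.

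\medskip\noindent\textbf{(B) Holomorphic lifts along one fibre.}
Restrict the family to a coordinate disc, with coordinate $t$, centred at a very general point. Let $F$ be the central orbifold fibre. Write $\nabla'$ for the $(1,0)$-part of the Chern connection and $\{\cdot,\cdot\}$ for the sesquilinear pairing of $L$-valued forms.

Call a smooth $L$-valued $(n,0)$-form $u$ on $\cX$ a representative of $\sigma_x$ if $dt\wedge u=dt\wedge\sigma_x$. Then $\dbar u=dt\wedge\eta$ for some $\eta$. For any two representatives, $f_*\{\dbar u,u'\}$ is a $(0,1)$-form divisible by $dt$. Hence
\begin{equation}\label{first}
f_*\{\dbar u,u'\}=0,\qquad \partial f_*\{u,u'\}=f_*\{\nabla'u,u'\}.
\end{equation}

Let $w$ be the lift of $\partial_t$ that is $\omega$-orthogonal to the fibres, and put $u^0_x=\iota_w(dt\wedge\sigma_x)$. The form $\omega\wedge u_x^0=-\iota_w\omega\wedge dt\wedge\sigma_x$ is divisible by $d\bar t$. Applying $\dbar$ shows that the corresponding $\eta^0$ is primitive on $F$.

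Write $\nabla'u_x^0=dt\wedge\alpha$. By \eqref{first} and the constancy of the products, $\alpha|_F$ is orthogonal to $H^0(F,K_F+L)$. So $\alpha|_F=\dbar^*\dbar\gamma$ for a smooth $(n,0)$-form $\gamma$ on $F$. Define an $(n-1,0)$-form $\chi_x$ on $F$ by $\omega\wedge\chi_x=i\dbar\gamma$. The identity $[\dbar^*,\omega\wedge]=i\nabla'$ gives
\begin{equation}\label{chi}
\nabla'\chi_x=\alpha|_F,\qquad\omega\wedge\chi_x\ \text{is $\dbar$-exact}.
\end{equation}
Extend $\chi_x$ smoothly to $\cX$ and put $u=u_x=u_x^0+dt\wedge\chi_x$. Then $\nabla'u=0$ at the points of $F$, and $\eta|_F=\eta^0|_F-\dbar\chi_x$ is still primitive.

We now compute as in \cite{Ber09}. Take $u'=u$ in \eqref{first}, apply $\partial$ to the first identity and $\dbar$ to the second, and use $\dbar\nabla'+\nabla'\dbar=\Theta$. At $t=0$ this gives
\[
0=\dbar\partial f_*\{u,u\}=f_*\{\Theta\wedge u,u\}+(-1)^{n+1}f_*\{\dbar u,\dbar u\}.
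\]
Since $\eta|_F$ is primitive of type $(n-1,1)$, this reads
\[
0=f_*\big(i\Theta\wedge i^{n^2}\{u,u\}\big)+\|\eta|_F\|^2\,i\,dt\wedge d\bar t.
\]
Both terms are non-negative, so both vanish. The vanishing of $\eta|_F$ says that $u_x$ is a holomorphic section of $(\Omega^n_\cX\otimes L)|_F$. Write it as $\iota_{v_x}(dt\wedge\sigma_x)$. Then $v_x$ is a meromorphic section of $T_\cX|_F$ lifting $\partial_t$, and $x\nu v_x$ is holomorphic. The vanishing of the first term says that $d\Phi(v_x)=0$.

\medskip\noindent\textbf{(C) The lift does not depend on $x$.}
For two non-zero linear forms we have $x'u^0_x=xu^0_{x'}$. So along $F$,
\[
x'u_x-xu_{x'}=dt\wedge\beta,\qquad\beta=x'\chi_x-x\chi_{x'}=-x'\,\iota_{v_x-v_{x'}}\sigma_x .
\]
Thus $\beta$ is a holomorphic $(n-1)$-form on $F$ with values in $L+\Phi^*\cO(1)$. By \eqref{chi}, $\omega\wedge\beta=\dbar\gamma'$ for some $\gamma'$.

The curvature of $L+\Phi^*\cO(1)$ is a multiple of $\Phi^*\omega_{FS}$, and $\Phi^*\omega_{FS}\wedge\beta=0$ because $d\Phi(v_x-v_{x'})=0$. Hence $\dbar\nabla'\beta=0$. Stokes' formula gives
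\[
\int_F\{\nabla'\beta,\nabla'\beta\}=\pm\int_F\{\beta,\dbar\nabla'\beta\}=0,
\]
so $\nabla'\beta=0$. Then $\int_F\{\omega\wedge\beta,\beta\}=\pm\int_F\{\gamma',\nabla'\beta\}=0$, so $\beta=0$. Therefore $v=v_x$ is independent of $x$, and $\nu v$ is holomorphic.

We read this on $X$. Near a general point of $D_j=\{z=0\}$ we have $z=\zeta_j^m$ and $mz\partial_z=\zeta_j\partial_{\zeta_j}$. The coefficients of $v$ in a frame of $T_X(-\log D)$ therefore have order at least $-(1-\gamma_j)$ in $z$. So $v$ is a section, along the central fibre, of
\[
\mathcal T=T_X(-\log D)\otimes\cO(P),\qquad P=\sum_j\lfloor1-\gamma_j\rfloor D_j .
\]
A component $D_j$ of $P$ has $\gamma_j\leqslant0\leqslant\delta_j$, and these numbers are not both zero. Hence $P$ is supported on the fixed divisor.

\medskip\noindent\textbf{(D) Integration.}
Return to the base $T$, with coordinates $t_i$, and consider
\[
(df,d\Phi):f_*\mathcal T\longrightarrow f_*\big((f^*T_T\oplus\Phi^*T_{\PP^r})\otimes\cO(P)\big).
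\]
Outside a proper analytic subset, both sheaves are vector bundles commuting with base change and the map has constant rank. By (C), the section $(\partial_{t_i},0)$ lies in the image at very general points. It therefore lies in the image subbundle. So over a neighbourhood of a very general point $t_0=0$ there are sections $v_i$ of $\mathcal T$ with $df(v_i)=\partial_{t_i}$ and $d\Phi(v_i)=0$.

Let $X_0\dashrightarrow V$ be given by Theorem \ref{GM}. By (a), a component of $P|_{X_0}$ is a fixed component of every system $|jm(K_{X_0}+\Delta_0)|$. It is therefore contracted on $V$. So for some $A\subset V$ of codimension $\geqslant2$, we may view $V\setminus A$ as an open subset of $X_0\setminus\Supp P$. Take $K$ and $\Omega$ from Lemma \ref{hartogs}.

For small fixed $t$, the time-one flow of $\sum t_iv_i$ is an open embedding $\psi_t$ of a neighbourhood of $K$ into $X_t$. It preserves $\Phi$ and each $D_j$. Hence $\psi_t^*s_i=c_ts_i$, where $c_t$ is a nowhere vanishing holomorphic function independent of $i$, and $c_t\to1$ as $t\to0$.

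By Lemma \ref{hartogs}, $(\psi_t,c_t)$ extends from $\Omega$ to a meromorphic map $V\dashrightarrow X_t\times\PP^1$. The polar divisor of $c_t$ misses $\Omega$, so it is empty and $c_t$ is constant. The identity $\psi_t^*s_i=c_ts_i$ now holds on all of $X_0$. Integrating the measure $(\sum|s_i|^2)^{1/m}$, whose mass is constant by (b), gives $\deg\psi_t=|c_t|^{2/m}$. For small $t$ this integer is $1$. This proves Theorem \ref{C}.\qed

\section{The Moduli Part over an Arbitrary Compact Base}\label{s:moduli}

\subsection{Hodge Lines}
Let $Z$ be a compact complex manifold, $D$ an snc divisor, and $Z^0=Z\setminus D$. Let $\mathbb W$ be a variation of pure Hodge structure on $Z^0$ with a lattice and a \emph{real} polarization. Suppose that the first non-zero step of the Hodge filtration of some complex direct summand of $\mathbb W$ has rank one. We call this line bundle, with the Hodge metric, a \emph{Hodge line}. By Griffiths' formula its curvature is the squared norm of its Higgs field, hence semipositive.

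We say that the Hodge line is \emph{Torelli} if, on a dense open set, the kernel of its curvature is contained in the kernel of the differential of the period map of $\mathbb W$.

A metric over $Z^0$ on a $\Q$-line bundle on $Z$ is \emph{moderate} if its local weights are $O(\log\log|\delta|^{-1})$, where $\delta$ is a small local equation of $D$. A Hermitian $\Q$-line bundle on $Z^0$ has at most one moderate extension, and moderate metrics pull back to moderate metrics.

\begin{prop}\label{hodge}
Let $\cM$ be a line bundle on $Z$ with a metric over $Z^0$, some positive power of which is a Torelli Hodge line. Suppose that for each component $P=\{t=0\}$ of $D$ there is $a_P\in\Q$ such that, near a general point of $P$, a generator $e$ satisfies
\begin{equation}\label{growth}
\log\|e\|=a_P\log|t|+O(\log\log|t|^{-1}).
\end{equation}
Then the metric on $\bar\cM=\cM+\sum a_PP$ is moderate. Moreover, there are a modification $\pi:Z'\to Z$, a fibre space $p:Z'\to S$ onto a projective manifold, and a nef and big $\Q$-line bundle $L$ on $S$, with $\pi^*\bar\cM\simeq p^*L$. On a dense Zariski open set the metric is pulled back from $S$.
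\end{prop}

\begin{proof}
We may assume that $\cM$ itself is the Hodge line.

\emph{Step 1: a rational polarization.} Let $Q$ be the polarization. The flat bilinear forms of the same symmetry form a vector space defined over $\Q$. Choose a rational one $Q'=Q(a\,\cdot,\cdot)$ with $a$ close to the identity. Then $b=\sqrt a$, defined by the binomial series, is flat and $Q$-self-adjoint, and $Q'=Q(b\,\cdot,b\,\cdot)$. The filtration $b^{-1}F^\bullet$ is a variation of Hodge structure on the same lattice, polarized by $Q'$. It is isomorphic through $b$ to the given one as a polarized real variation. So we may assume that $Q$ is rational.

\emph{Step 2: growth.} Let $D=\{t_1\cdots t_r=0\}$ locally. After a cover $t_i=\tau_i^k$ the local monodromies are unipotent. By the nilpotent orbit theorem and the norm estimates \cite{Sch73,CKS86}, the Hodge line has a generator $e_0$ on the punctured polydisc with $\log\|e_0\|=O(\log\log|\delta|^{-1})$. By \eqref{growth}, the function $(e/e_0)\prod\tau_i^{-ka_i}$ and its inverse extend holomorphically across the general points of the boundary, hence everywhere. So the metric on $\bar\cM$ is moderate. Its weights are plurisubharmonic (psh) on $Z^0$, so they extend to psh functions with zero Lelong numbers.

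\emph{Step 3: the quotient.} Let $\phi:Z^0\to G_{\mathbb Z}\backslash\mathcal D$ be the period map, where $G_{\mathbb Z}$ is the automorphism group of the polarized lattice. The period map of a polarized integral variation on a punctured polydisc is, after shrinking, definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite[Theorem 4.1]{BKT20}. Cover $Z$ by finitely many polydiscs. The analytic set
\[
R=\{(z,z')\in Z^0\times Z^0:\phi(z)=\phi(z')\}
\]
is then definable. Bounded definable sets have finite volume, so each pure-dimensional part of $R$ has finite volume. By Bishop's extension theorem \cite{Bis64}, its closure $\bar R\subset Z\times Z$ is analytic.

For general $z$, the fibre $\bar R_z$ is reduced and is the closure of $\phi^{-1}\phi(z)$. Flattening $\bar R\to Z$ gives a meromorphic map $z\mapsto[\bar R_z]$ to the Douady space of $Z$. On a dense Zariski open set it has the same fibres as $\phi$. Resolve it and take the Stein factorization. We obtain a fibre space $p:Z'\to S$ of compact manifolds, such that $\phi$ is constant on its general fibres and $\ker dp=\ker d\phi$ at general points.

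\emph{Step 4: descent.} On a general fibre of $p$ the Hodge filtration is flat. The monodromy there lies in the stabilizer of a point of $\mathcal D$. This is a finite subgroup of $G_{\mathbb Z}$, so its order is bounded. Hence for some $j$, the line bundle $j\bar\cM$ has a section of constant non-zero norm on the part of a general fibre lying in $Z^0$. The metric is moderate, so this section trivializes $j\bar\cM$ on the whole fibre.

By flattening, assume for the moment that $p$ is equidimensional, with $Z'$ normal and $S$ smooth. Let $\epsilon$ be a local generator of the line bundle $L_0=(p_*\cO(j\bar\cM))^{**}$. The divisor $E$ of $p^*\epsilon$ is vertical, and $\|p^*\epsilon\|$ is constant on general fibres. Let $W$ lie over a prime divisor $\{t=0\}$ of $S$ with multiplicity $b$. Then
\[
\frac{\operatorname{coeff}_WE}{b}=\lim_{t\to0}\frac{\log\|p^*\epsilon\|}{\log|t|},
\]
the limit being taken along a general transversal disc in $S$. This does not depend on $W$. So $E=p^*E_0$ for a $\Q$-divisor $E_0$, and $\bar\cM$ pulls back to $p^*L$ with $L=(L_0+E_0)/j$.

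The metric descends to $L$ over a Zariski open set. Its weights are psh there, and they are locally bounded above because their pull-backs are. So they extend to psh functions on $S$. Their Lelong numbers vanish, since those of their pull-backs do. By the Torelli property, the curvature is smooth and strictly positive on some open set.

On a compact complex manifold, a line bundle with a positive curvature current whose absolutely continuous part has a top power of positive mass is big \cite[Theorem 1.3]{Pop08}. So $L$ is big and $S$ is Moishezon. Replace $S$ by a projective modification and $Z'$ by a suitable smooth model. Then $L$ is nef, because the Lelong numbers vanish \cite{Dem92}.
\end{proof}

\subsection{Fibres of Kodaira Dimension Zero}\label{ss:klt}
Let $g:X\to Z$ be a fibre space between compact complex manifolds satisfying (P) or (M). Let $\Delta$ be a $\Q$-divisor with snc support and coefficients in $[0,1]$, such that $\kappa(G,K_G+\Delta_G)=0$ for the very general fibre $G$. Fix an even, sufficiently divisible $m$, so that
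\[
\cM=\big(g_*\cO_X(m(K_{X/Z}+\Delta))\big)^{**}
\]
is a line bundle. Its local generators $e$ are relative $m$-forms. They all have the same horizontal divisor, which we write as $-m\Gamma$. Then $\Gamma\leqslant\Delta$, and $\kappa(G,\Gamma^-|_G)=0$ because $\Gamma^-\leqslant\Delta-\Gamma$.

After modifications we may assume that $g$ is \emph{prepared}. By this we mean that there is an snc divisor $D\subset Z$ with three properties:
\begin{itemize}
\item $g^{-1}(D)\cup\Supp\Delta\cup\Supp\Gamma$ is an snc divisor;
\item $X$ and all strata of this divisor are smooth over $Z^0=Z\setminus D$;
\item (P) or (M) holds over all of $Z^0$.
\end{itemize}
For a prime divisor $P\subset Z$ and a generator $e$ at its general point, put
\[
a_P=\min_W v_W(e)/b_W .
\]
Here $W$ runs over the prime divisors mapping onto $P$, and $b_W$ is the multiplicity of $W$ in $g^*P$. Then $a_P=0$ unless $P\subset D$. The \emph{moduli part} is
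\[
M=\tfrac1m\Big(\cM+\sum a_PP\Big).
\]
For divisible $\ell$, a section of $\ell M$ is thus a relative $\ell$-form with horizontal divisor $-\ell\Gamma$, and with $v_W\geqslant0$ for every $W$ that maps onto a divisor of $Z$.

\begin{prop}\label{moduli}
Suppose that the coefficients of $\Gamma$ are $<1$, or that $g$ is a K\"ahler fibre space. On a suitable higher prepared model there are a fibre space $p:Z\to S$ onto a projective manifold and a nef and big $\Q$-line bundle $L$ with $M\simeq p^*L$.

In the first case, for every $e\in H^0(Z,\ell M)$ the function $z\mapsto\int_{X_z}|e|^{2/\ell}$ is pulled back from $S$ on a dense Zariski open set.
\end{prop}

This is an analogue of Ambro's theorem \cite{Amb05} for projective varieties. It suffices to give $\cM$ a metric satisfying the hypotheses of Proposition \ref{hodge}. Indeed, we then prepare $g$ over a modification of $Z'$ without changing its general fibre. The new moduli part is the pull-back of the old one, since both are moderate extensions.

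In the rest of this subsection the coefficients of $\Gamma$ are $<1$, and we put
\[
\|e\|_z=\Big(\int_{X_z}|e|^{2/m}\Big)^{m/2}.
\]

\begin{lem}\label{lgrowth}
This metric satisfies \eqref{growth}.
\end{lem}

\begin{proof}
Over a general point of $P=\{t=0\}$ there are local coordinates with $g(w,x,z')=(t,z')$ and $t=w_1^{b_1}\cdots w_r^{b_r}$, in which
\[
e=\text{unit}\cdot\prod_i w_i^{v_i}\prod_j x_j^{-m\gamma_j}\,(d\log w_2\wedge\dots\wedge d\log w_r\wedge dx)^{m},\qquad v_i=v_{\{w_i=0\}}(e).
\]
We have $\prod|w_i|^{v_i}\leqslant|t|^{a_P}$ and $\gamma_j<1$. So each chart contributes at most $C|t|^{2a_P/m}|\log|t||^{r-1}$ to the integral. A chart at a general point of a divisor realizing the minimum contributes at least $C^{-1}|t|^{2a_P/m}$.
\end{proof}

\begin{lem}\label{ltorelli}
Up to a constant factor in the metric, $\cM|_{Z^0}$ is a Torelli Hodge line.
\end{lem}

\begin{proof}
\emph{The variation.} Over a ball $U\subset Z^0$ choose a generator $e$. Let $\hat G_z\to X_z$ be the normal cyclic cover of degree $m$, possibly disconnected, on which $\sigma=e^{1/m}$ is defined. These covers form an equisingular family with quotient singularities. With $d=\dim G$, the groups $H^d(\hat G_z,\Q)$ form a variation of Hodge structure, contained in that of a simultaneous resolution. Under (M) we use here that Moishezon manifolds have a Hodge decomposition.

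The form $\sigma$ is square integrable, so it lies in $H^{d,0}$. The part of $H^{d,0}$ on which the Galois group $\boldsymbol\mu_m$ acts by the character $\chi$ of $\sigma$ is $\sigma\cdot H^0(X_z,\lceil-\Gamma_z\rceil)$. It has dimension one for very general $z$, hence for all $z$.

Let $V_z$ be the smallest rational sub-Hodge structure of $H^d(\hat G_z)$ containing $H^{d,0}$. It is a bimeromorphic invariant of $\hat G_z$, since pull-back to a resolution is injective on $H^d$ and bijective on $H^{d,0}$. For a fixed rational subspace, being a sub-Hodge structure containing $H^{d,0}$ is a closed analytic condition on $z$. So there is a smallest rational subvariation $\mathbb V$ containing $H^{d,0}$, and $V_z=\mathbb V_z$ outside countably many proper analytic subsets of $U$. The subvariation $\mathbb V$ is stable under $\boldsymbol\mu_m$.

The covers defined by two generators are locally isomorphic, canonically up to $\boldsymbol\mu_m$. Hence $\mathbb W=(\mathbb V^{\otimes m})^{\boldsymbol\mu_m}$ is a variation with a lattice on all of $Z^0$. The first step of the Hodge filtration of its summand $\mathbb V_\chi^{\otimes m}$ is spanned by $\sigma^{\otimes m}$, and we identify it with $\cM$.

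\emph{The polarization.} Under (M), $V_z$ is primitive on a projective resolution of $\hat G_z$. Indeed, the kernel of the product with an ample class is a rational sub-Hodge structure containing $H^{d,0}$. So the cup product, with the usual sign, polarizes $\mathbb V_z$ for very general $z$.

Under (P), the flat class $\omega$ has type $(1,1)$ everywhere, by analytic continuation. Its pull-back to $\hat G_z$ is K\"ahler for some $z$. It therefore defines a flat Lefschetz decomposition, and a flat real form that polarizes $\mathbb V_z$ at that point.

In both cases we have a flat non-degenerate form that is compatible with the Hodge decomposition everywhere and is a polarization at one point. Signatures are locally constant, so it is a polarization everywhere. On $H^{d,0}$ it is the cup product, so the Hodge norm of $\sigma^{\otimes m}$ is a constant times $\|e\|$.

\emph{The Torelli property.} The kernel of the curvature is the kernel of the differential of the map $\lambda:U\to\PP(\mathbb V_\C)$, $z\mapsto[\sigma_z]$. Take a very general point, where $\lambda$ has maximal rank, and let $T$ be a small connected piece of the level set through it. Along $T$ we can rescale $e$ so that the class of $\sigma$ is constant. Then $\|e\|$ is constant on $T$.

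By Lemma \ref{hyp}(b), Theorem \ref{C} applies over $T$, with the boundary $\Gamma^+$ and the single section $e$. So the covers $\hat G_z$ are bimeromorphic for very general $z\in T$, and the rational Hodge structures $\mathbb V_z=V_z$ are isomorphic. The Hodge filtration of $\mathbb V$ thus takes countably many values at these points, and so it is constant on $T$. The required inclusion of kernels holds at very general points. By continuity it holds wherever $\lambda$ has maximal rank.
\end{proof}

This proves Proposition \ref{moduli} in the first case.

\subsection{The Log Canonical Case}
This subsection is needed only for the lc case of Theorem \ref{B}. Suppose that $g$ is a K\"ahler fibre space and that $\Gamma^{=1}$, the sum of the components of coefficient one, is not zero. Following \cite{FG14}, we pass to a minimal \emph{lc stratum} $\Sigma$. An lc stratum is a connected component of an intersection of components of $\Gamma^{=1}$.

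The stratum $\Sigma$ dominates $Z$ and is smooth over $Z^0$. The residue $\Res e$ is a relative $m$-form on $\Sigma$. Its horizontal divisor is $-m\Gamma_\Sigma$, where $\Gamma_\Sigma$ has coefficients $<1$. Let $\Sigma_z^1,\dots,\Sigma_z^c$ be the components of $\Sigma_z$, and put
\[
\|e\|_z=\prod_{i=1}^c\Big(\int_{\Sigma_z^i}|\Res e|^{2/m}\Big)^{m/(2c)}.
\]

\begin{lem}
Up to a constant factor in the metric, $\cM^{\otimes c}|_{Z^0}$ is a Torelli Hodge line.
\end{lem}

\begin{proof}
We first show that $\kappa(\Sigma_z^i,\Gamma_\Sigma^-)=0$ for very general $z$. Consider the smooth models of $G=X_z$ on which $e$ has an snc divisor. We claim that their minimal lc strata, equipped with the residues of $e$, are the same up to bimeromorphic equivalence.

By weak factorization for compact complex manifolds \cite[Theorem 0.3.1]{AKMW}, it suffices to treat one blow-up whose centre has normal crossings with the divisor. If the centre is not an lc stratum, it contains none, the exceptional divisor has coefficient $<1$, and the lc strata are replaced by their strict transforms. If it is an lc stratum, each minimal stratum is disjoint from it or contained in it. In the latter case the stratum is replaced by isomorphic copies with the same residue. This proves the claim.

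Next, $\kappa(\Gamma_\Sigma^-)$ is the same on all snc models of a minimal stratum. Indeed, write $\Gamma_\Sigma=\sum\gamma_jD_j$. A divisor $E$ on a higher model has log discrepancy at least $\sum(1-\gamma_j)\ord_ED_j$, which exceeds $1$ if $E$ lies over $\Supp\Gamma_\Sigma^-$. So the support of the new negative part contains the preimage of the old one, and differs from it only by exceptional divisors.

Now take $G\dashrightarrow V$ from Theorem \ref{GM}. Since $K_V+\Delta_V\sim_\Q0$, the form $e$ has divisor $-m\Delta_V$ on $V$. Choose a log resolution of the dlt pair $(V,\Delta_V)$ that is an isomorphism over its snc locus. Its lc strata map bimeromorphically onto the lc centres of $(V,\Delta_V)$. These centres are normal and carry an effective different \cite[\S4.2]{Kol13}. So on this model $\Gamma_\Sigma^-$ is exceptional, and its Iitaka dimension is zero.

Lemma \ref{ltorelli} therefore applies to $(\Sigma,\Gamma_\Sigma^+)$ over the finite \'etale cover of $Z^0$ given by the Stein factorization. Take the tensor product of the resulting variations over the $c$ sheets. It is defined on $Z^0$, and $\cM^{\otimes c}$ is a Hodge line in it. The curvature is a sum of $c$ semipositive forms, so its kernel is the intersection of their kernels. Hence this Hodge line is Torelli.
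\end{proof}

\begin{lem}
This metric satisfies \eqref{growth}.
\end{lem}

\begin{proof}
Work near a general point of $P$, and let $\Sigma_1$ be a connected component of $\Sigma$ over this neighbourhood. Apply the computation of Lemma \ref{lgrowth} to the Stein factorization of $\Sigma_1$. Each factor belonging to $\Sigma_1$ satisfies \eqref{growth} with the exponent $\min v_W(e)/b_W$, now taken over the $W$ that meet $\Sigma_1$. We must show that this minimum is $a_P$.

Restrict to a transversal disc passing through a very general point of $Z$. We may assume that $X$ is K\"ahler. Put
\[
\Theta=\Gamma+\sum_W\Big(1-\frac{v_W(e)-a_Pb_W}m\Big)W .
\]
By \eqref{vord}, $K_X+\Theta\sim_\Q0$. The coefficients of $\Theta$ are $\leqslant1$, and the vertical part $S^v$ of $\Theta^{=1}=S^h+S^v$ is not empty. We must show that $\Sigma_1$ meets $S^v$.

Suppose that it does not. After blowing up $\Sigma_1$, we may assume that it is a component of $S^h$. Let $J=\lceil\Theta^-\rceil$. Then
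\[
J-\Sigma_1-S^v=K_X+\mathcal L+(S^h-\Sigma_1),
\]
where $\mathcal L$ is a line bundle that is $\Q$-linearly equivalent to the fractional part $\{\Theta\}$.

Let $\pi:X'\to X$ be a functorial resolution of the cyclic cover associated with $\mathcal L$ and $\{\Theta\}$. Then $K_X+\mathcal L$ is a direct summand of $\pi_*K_{X'}=R\pi_*K_{X'}$. Locally the cover does not involve the coordinates defining $S^h$. So $D'=\pi^*(S^h-\Sigma_1)$ is a reduced snc divisor, and its strata are K\"ahler and dominate the disc. In this situation $R^1(g\pi)_*\cO(K_{X'}+D')$ is locally free \cite[Theorem 1.1(iv)]{FF}. Hence $R^1g_*\cO(J-\Sigma_1-S^v)$ is torsion free.

Consider the sequence
\[
0\to\cO(J-\Sigma_1-S^v)\to\cO(J)\to\cO_{\Sigma_1}(J)\oplus\cO_{S^v}(J)\to0,
\]
and let $1_J$ be the canonical section of $\cO(J)$. The non-zero section $(0,1_J)$ of the quotient is supported on the central fibre. Its image in $R^1g_*$ is torsion, hence zero, so it lifts to a section of $\cO(J)$ near that fibre. This lift is non-zero and vanishes on $\Sigma_1$. But on a very general fibre, $H^0(G,J|_G)$ is spanned by $1_J$, which does not vanish identically on $\Sigma_1$. This is a contradiction.
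\end{proof}

This completes the proof of Proposition \ref{moduli}.

\section{Projective Fibre Spaces with Fibres of Log General Type}\label{s:proj}

We use three facts about families of stable pairs $(\cZ,\cC)\to H$.
\begin{itemize}
\item[(S1)] Take an algebraic family of projective klt pairs of log general type. After a generically finite base change, the log canonical models of its general members \cite{BCHM} are pulled back from a stable family of maximal variation over a projective manifold. This follows from the projectivity of the moduli space and the existence of a finite cover carrying a family \cite[Theorem 1.1 and \S6]{KP17}.
\item[(S2)] For such a family of maximal variation, $K_{\cZ/H}+\cC$ is big \cite[Proposition 2.15]{PX17}.
\item[(S3)] Let $\pi:(\cZ_1,\cC_1)\to Y_1$ be the pull-back of such a family to a manifold dominating $H$, and let $Q\subset Y_1$ be a smooth divisor. Then $(\cZ_1,\cC_1+\pi^*Q)$ is lc \cite[Chapter 4]{Kol23}. Since $\pi$ is projective, this can be checked over the spectra of the local rings of $Y_1$, so $Y_1$ need not be algebraic.
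\end{itemize}

Let $Z\to Y$ be a fibre space and $Y_1\to Y$ a generically finite surjection. We write $Z_1\to Z$ for the finite normal cover bimeromorphic to the main component of $Z\times_YY_1$.

\begin{prop}\label{proj}
Let $h:Z\to Y$ be a projective fibre space between compact complex manifolds. Let $C$ be an effective horizontal $\Q$-divisor such that, for very general $y$, the pair $(Z_y,C_y)$ is klt and $K_{Z_y}+C_y$ is big.

Then there are a generically finite surjection $Y_1\to Y$ from a compact manifold, a surjection $Y_1\to H$ onto a projective manifold, a stable family $(\cZ,\cC)\to H$, and a bimeromorphic map $Z_1\dashrightarrow\cZ\times_HY_1$ over $Y_1$, such that:
\begin{itemize}
\item[\rm(a)] on a general fibre this is the map to the log canonical model;
\item[\rm(b)] $K_{\cZ/H}+\cC$ is big;
\item[\rm(c)] every section $u$ of $m(K_{\cZ/H}+\cC)$, viewed as a relative $m$-form on $Z_1$, satisfies $v_P(u)\geqslant0$ for all prime divisors $P\subset Z_1$ that do not dominate $Y$.
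\end{itemize}
\end{prop}

\begin{proof}
Over a dense Zariski open subset of $Y$, embed $Z$ in a projective bundle $\PP(E)$ with linearly non-degenerate fibres. Here $E$ is a direct image sheaf, so it extends to a vector bundle, of rank $r+1$, on a modification of $Y$. The bundle of projective frames of $E$ is Zariski open in the compact manifold $\mathrm{Fr}=\PP(\operatorname{Hom}(\C^{r+1},E))$.

A general point of $\mathrm{Fr}$ determines an embedding of $Z_y$, and of the fibres of the components of $C$, in $\PP^r$. By flattening, this defines a meromorphic map $\rho$ from $\mathrm{Fr}$ to a product of Hilbert schemes. Its image $\mathcal H$ is a projective variety, by the theorems of Remmert and Chow.

A klt pair of log general type has finitely many automorphisms. So $\rho$ maps a general fibre of $\mathrm{Fr}\to Y$ generically finitely onto the closure of an orbit of $\mathrm{PGL}_{r+1}$. Cut $\mathcal H$ by $\dim\mathrm{PGL}_{r+1}$ general hyperplanes. The resulting subvariety meets a general orbit in a non-empty finite set. Its preimage therefore has a component $Y_1$ that is generically finite and surjective over $Y$.

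On a dense Zariski open subset of $Y_1$, the family $(Z,C)$ is pulled back from an algebraic family over the projective variety $\rho(Y_1)$. Apply (S1) and (S2) to this algebraic family. Replace $Y_1$ by a smooth model of a main component of the corresponding base change. This gives (a) and (b).

For (c), we may modify $Y_1$ so that $P$ maps onto a divisor $Q$, with multiplicity $b$. By (S3), the coefficient of $P$ in the crepant pull-back of $\cC_1$ is at most $1-b$. So $\ord_Pu\geqslant m(b-1)$, and (c) follows from \eqref{vord}.
\end{proof}

\section{Proof of the Main Theorem}\label{s:main}

We prove Theorems \ref{A} and \ref{B} together. We may assume $k:=\kappa(F,K_F+\Delta_F)\geqslant0$ and $\kappa(Y,N)\geqslant0$. Sections of multiples of $K_f+\Delta^\hor+f^*N$ on a modification of $X$ descend to $X$. So we may also assume that $\Delta$ is horizontal with snc support, and in Theorem \ref{A} that $f$ itself satisfies (P) or (M).

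\subsection{The Relative Iitaka Fibration}
For divisible $m$, resolve the map $X\dashrightarrow\PP(f_*\cO(m(K_{X/Y}+\Delta)))$ and take the Stein factorization. We obtain a modification $X'\to X$ and fibre spaces of compact manifolds
\[
X'\xrightarrow{\ g\ }Z\xrightarrow{\ h\ }Y,
\]
where $h$ is projective of relative dimension $k$. Give $X'$ the part $\Delta'$ of the boundary of \S\ref{ss:conv} that is horizontal over $Y$. The very general fibre of $g$ has log Kodaira dimension zero \cite[Theorem 5.10]{Uen75}. By Lemma \ref{hyp}(a) we may assume that $g$ satisfies (P) or (M).

Passing to higher models, we may further assume the following. The strict transform of each prime divisor of $X$ maps onto $Z$ or onto a divisor of $Z$. The map $g$ is prepared, and $M\simeq p^*L$ as in Proposition \ref{moduli}.

Let $P\subset Z$ be a prime divisor dominating $Y$, and let $e$ generate $\ell M$ at its general point, so that $\min_W v_W(e)/b_W=0$. With $\delta_W=\operatorname{coeff}_W\Delta'$, put
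\[
\beta_P=\min_W\frac{v_W(e)/\ell+b_W-1+\delta_W}{b_W},\qquad B=\sum_P\beta_PP .
\]
Then $B$ is effective and is supported on the snc divisor $D$. Taking $W$ with $v_W(e)=0$ shows that $\beta_P\leqslant1$, and that $\beta_P<1$ in the klt case.

For very general $y$ and divisible $\ell$, multiplication of forms gives an isomorphism
\begin{equation}\label{iso}
H^0\big(Z_y,\ell(K_{Z_y}+B_y+M_y)\big)\simeq H^0\big(X_y,\ell(K_{X_y}+\Delta_y)\big).
\end{equation}
Indeed, a form on the right is proportional to $e$ on the very general fibre of $g$. So locally it equals $e\cdot g^*u$ with $u$ meromorphic. By \eqref{vord}, the pole conditions along the divisors mapping onto $P$ say exactly that $\ord_Pu\geqslant-\ell\beta_P$. Conversely, such a product satisfies the pole condition along every divisor that maps onto $Z_y$ or onto a divisor of $Z_y$. These include all prime divisors of $X_y$.

In particular, $K_{Z_y}+B_y+M_y$ is big.

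\subsection{Choice of a Boundary on $Z$}
In the klt case put $B^\circ=B$. Otherwise put $B^\circ=(1-\delta)B$, with $\delta>0$ rational and so small that $K_{Z_y}+B^\circ_y+M_y$ is still big for very general $y$. In both cases $(Z,B^\circ)$ is klt.

Choose non-constant generators $\varphi_1,\dots,\varphi_s$ of the field $\C(S)$. Since $L$ is big, we can write $L\sim_\Q A+\Lambda_1$ with $A$ ample and $\Lambda_1$ effective. We can do this so that $\Supp\Lambda_1$ contains the zeros and poles of all $\varphi_i$ and all $\varphi_i-1$.

Since $L$ is nef, $(1-\varepsilon)L+\varepsilon A$ is ample. Let $\Lambda\sim_\Q L$ be the sum of $\varepsilon\Lambda_1$ and a general effective $\Q$-divisor in this ample class. For small $\varepsilon$ the pair $(Z,B^\circ+p^*\Lambda)$ is klt, by Bertini's theorem.

Let $C$ be the part of $B^\circ+p^*\Lambda$ that is horizontal over $Y$, and apply Proposition \ref{proj} to $(Z,C)\to Y$. Fix a sufficiently divisible $\ell$ and a section $e\in H^0(Z,\ell M)$ with divisor $\ell p^*\Lambda$. We take $\ell$ so large that each $\varphi_ie$ is also a section of $\ell M$. Let $I$ be the set of indices $i$ for which $\varphi_i$, as a function on $Z$, is pulled back from $Y$.

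\subsection{Construction of Sections}
Let $\tau:X_1\to X$ be the finite cover induced by $Y_1\to Y$. For $u\in H^0(\cZ,j\ell(K_{\cZ/H}+\cC))$, consider the relative $j\ell$-form $e^ju$ of $X_1$ over $Y$. We claim that
\begin{equation}\label{sec}
e^ju\in H^0\big(X_1,j\ell\,\tau^*(K_f+\Delta)\big).
\end{equation}
It suffices to check this along each prime divisor $W_1$ of $X_1$. If $W_1$ is horizontal, it follows from \eqref{iso} and Proposition \ref{proj}(a).

If $W_1$ is vertical, then $W=\tau(W_1)$ maps onto a vertical divisor of $Z$. So $W_1$ maps onto a vertical divisor $P_1$ of $Z_1$, with some multiplicity $b$. We have $v_W(e)\geqslant0$, and hence $v_{W_1}(e)\geqslant0$ by Lemma \ref{add}. The same lemma and Proposition \ref{proj}(c) give
\[
v_{W_1}(e^ju)=j\,v_{W_1}(e)+b\,v_{P_1}(u)\geqslant0 .
\]
By Lemma \ref{add} again, $v_{W_1}$ is the order as a section of $j\ell\,\tau^*K_f$. This proves \eqref{sec}. For $i\in I$, the same argument applies to $\varphi_ie^ju$, because $\varphi_i$ has no horizontal pole.

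Since $K_{\cZ/H}+\cC$ is big, the ratios of sections of multiples of $\tau^*(K_f+\Delta)$ include $\C(\cZ)$ and the $\varphi_i$ with $i\in I$. Let $\mathbb K$ be the field of meromorphic functions on $Y_1$ generated by $\C(H)$ and these $\varphi_i$, and let $d$ be its transcendence degree.

Now multiply by sections of multiples of $N$. The ratios of sections of multiples of $\tau^*(K_f+\Delta+f^*N)$ include $\max\{d,\kappa(Y,N)\}$ algebraically independent functions on $Y_1$. They also include $k$ functions from $\C(\cZ)$ that are algebraically independent on a general fibre. The Iitaka dimension is invariant under finite pull-back \cite[Theorem 5.13]{Uen75}. Therefore
\begin{equation}\label{bound}
\kappa(X,K_f+\Delta+f^*N)\geqslant k+\max\{d,\kappa(Y,N)\}.
\end{equation}
This proves Theorem \ref{B}.

\subsection{End of the Proof}
Assume the hypotheses of Theorem \ref{A}, so that $B^\circ=B$. By \eqref{bound}, it remains to prove that $\Var(f,\Delta)\leqslant d$.

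Modify $Y_1$ so that it maps to a projective model of $\mathbb K$, and take the Stein factorization $q:Y_1\to H'$. Then $\dim H'=d$. Let $T$ be a sufficiently small dense Zariski open subset of a very general fibre of $q$. It maps to one point of $H$; let $(Z^c,C^c)$ be the corresponding stable pair. We then have a bimeromorphic map $Z_T\dashrightarrow Z^c\times T$, which on each fibre is the map to the log canonical model of $(Z_t,C_t)$.

We claim that each $\varphi_i$, viewed as a function on $Z^c\times T$, is independent of $t$. For $i\in I$ this holds by the definition of $q$. For $i\notin I$, the function $\varphi=\varphi_i(\cdot,t)$ is not constant. The map $Z_t\dashrightarrow Z^c$ extracts no divisor, and $C^c$ is the push-forward of $C_t$. So the divisors of $\varphi$ and $\varphi-1$ are supported on $C^c$.

These two divisors determine $\varphi$: the equations $\varphi'=a\varphi$ and $\varphi'-1=b(\varphi-1)$, with constants $a$ and $b$, force $a=b=1$. So there are only countably many possibilities for $\varphi$, and the claim follows.

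Hence the map $p:Z^c\times T\dashrightarrow S$ is independent of $t$. By Proposition \ref{moduli}, so is the function
\[
\varrho(z)=\int_{X'_{(z,t)}}|e|^{2/\ell}.
\]

Choose $m=j\ell$ such that a basis $u_0,\dots,u_r$ of $H^0(Z^c,m(K_{Z^c}+C^c))$ generates the log canonical ring in the degrees divisible by $m$. Put $s_a=e^ju_a$. After shrinking $T$, these are sections of $m(K_{X_T/T}+\Delta)$. By \eqref{iso} they satisfy condition (a) of Theorem \ref{C}. Condition (b) follows from Fubini's theorem:
\[
\int_{X_t}\frac{s_a\bar s_b}{(\sum_c|s_c|^2)^{1-1/m}}=\int_{Z^c}\frac{\varrho\,u_a\bar u_b}{(\sum_c|u_c|^2)^{1-1/m}} .
\]
Local K\"ahler modifications exist by Lemma \ref{hyp}(b). Theorem \ref{C} now shows that the fibres over very general points of $T$ are equivalent. So $\Var(f,\Delta)\leqslant d$, which gives the first inequality of Theorem \ref{A}.

For the second, take $N=K_Y$ and note that $K_X+\Delta-(K_f+\Delta^\hor+f^*K_Y)$ is effective.\qed

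\section{Geometric Orbifold Version and Counterexamples}\label{s:last}

Let $(X,\Delta)$ be lc. Campana's \emph{orbifold base} \cite{Cam04} of a fibre space $f:X\to Y$ is
\[
B_{f,\Delta}=\sum_Q\min_W\Big(1-\frac{1-\operatorname{coeff}_W\Delta}{b_W}\Big)Q .
\]
Here $Q$ runs over the prime divisors of $Y$, and $W$ over those mapping onto $Q$, with multiplicity $b_W$.

We say that $f$ is \emph{neat} if there is a modification $\mu:X\to X_0$ onto a manifold with two properties: it contracts every prime divisor whose image in $Y$ has codimension $\geqslant2$, and $K_X+\Delta-\mu^*(K_{X_0}+\mu_*\Delta)$ is effective. By \S\ref{ss:conv}, every fibre space has a neat model.

\begin{thm}\label{orb}
In the situation of Theorem \ref{B}, suppose that $(X,\Delta)$ is lc and that $f$ is neat. Then
\[
\kappa(X,K_X+\Delta)\geqslant\kappa(F,K_F+\Delta_F)+\kappa(Y,K_Y+B_{f,\Delta}).
\]
In the situation of Theorem \ref{A}, the last term may be replaced by its maximum with $\Var(f,\Delta)$, provided that it is non-negative.
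\end{thm}

\begin{proof}
By \eqref{vord}, the divisor $R_f+\Delta-\Delta^\hor-f^*B_{f,\Delta}$ has a non-negative coefficient along every $W$ that maps onto $Y$ or onto a divisor. So there is an effective $\mu$-exceptional divisor $E$ such that
\[
K_X+\Delta+E-\big(K_f+\Delta^\hor+f^*(K_Y+B_{f,\Delta})\big)
\]
is effective. Neatness gives
\[
\kappa(X,K_X+\Delta+E)\leqslant\kappa(X_0,K_{X_0}+\mu_*\Delta)\leqslant\kappa(X,K_X+\Delta).
\]
Apply Theorem \ref{B} or Theorem \ref{A} with $N=K_Y+B_{f,\Delta}$.
\end{proof}

\begin{ex}
The torus bundle of \cite[Remark 15.3]{Uen75} is a smooth K\"ahler fibre space that violates $C_{n,m}$. So the class $\omega$ in (P) must be invariant under monodromy, and ``Moishezon'' in (M) cannot be replaced by ``K\"ahler''.
\end{ex}

\begin{ex}
The variation term fails for lc pairs, even projective ones. Let $A$ be a very ample line bundle on an elliptic curve $Y$. On $P=\PP(\cO_Y^{\oplus4}\oplus A)$ we have fibre coordinates $x_0,\dots,x_3\in H^0(\cO(1))$ and $w\in H^0(\cO(1)-A)$. Let
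\[
X=\Big\{q(x)+\sum_{i=1}^4w^ig_i(x)=0\Big\}\subset P,\qquad\Delta=X\cap\{w=0\}.
\]
Here $q$ defines a smooth quartic surface, and $g_i$ is a general form of degree $4-i$ with coefficients in $H^0(Y,iA)$.

Then $X$ and $\Delta$ are smooth. Since $K_P=\cO(-5)+A$, we have $K_X+\Delta\sim0$. The general fibres are smooth quartic threefolds. Their moduli are not constant, because the values of the $g_i$ at two points of $Y$ can be chosen independently. Birational smooth quartic threefolds are isomorphic \cite{IM71}. So $\Var(f,\Delta)=1$, while $\kappa(X,K_X+\Delta)=\kappa(F,K_F+\Delta_F)=\kappa(Y)=0$.
\end{ex}

\appendix
\section{Proof of Lemma \ref{hartogs}}\label{app}

We use Ivashkovich's theorem \cite{Iva92}: a meromorphic map from a domain in a Stein manifold to a compact K\"ahler manifold extends meromorphically to the envelope of holomorphy. The theorem also holds for targets in the class $\mathcal C$. To see this, replace the target by a K\"ahler model of the Zariski closure of the image.

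\medskip\noindent\textbf{(A) Local extension.}
We claim that each $a\in V$ has a connected neighbourhood $V_a$ containing a non-empty open set $\Omega_a\Subset V\setminus A$ with two properties. Every hypersurface of $V_a$ meets $\Omega_a$, and every holomorphic map $\psi:\Omega_a\to M$ extends meromorphically to $V_a$. If $a\notin A$, take $\Omega_a=V_a$ to be a small ball.

Let $a\in A$ and $n=\dim V$. Choose a finite surjection $\pi$ from a neighbourhood of $a$ onto a neighbourhood of $0\in\C^n$, of degree $d$, with $\pi^{-1}(0)=\{a\}$. Choose coordinates $(z',z'')\in\C^{n-2}\times\C^2$ in which $0$ is an isolated point of $\pi(A)\cap\{z'=0\}$. For $\varepsilon\ll\varrho\ll1$, the closure of
\[
U=\{|z'|<\varepsilon,\ \varrho<|z''|<2\varrho\}
\]
misses $\pi(A)$. The envelope of holomorphy of $U$ is $\hat U=\{|z'|<\varepsilon,\ |z''|<2\varrho\}$. Put $V_a=\pi^{-1}(\hat U)$ and $\Omega_a=\pi^{-1}(U)$. Every hypersurface of $\hat U$ meets $U$, which gives the first property.

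Embed $V_a$ over $\hat U$ as a closed subspace of $\hat U\times\PP^r$. The graph of $\psi$ defines a holomorphic map $U\to\operatorname{Sym}^d(\PP^r\times M)$, and this map extends meromorphically to $\hat U$. So the graph extends to an analytic subset of $\hat U\times\PP^r\times M$, each of whose components maps onto $\hat U$. By the identity principle this subset lies in $V_a\times M$. Its projection to $V_a$ is proper and is an isomorphism over $\Omega_a$. It is therefore the graph of a meromorphic extension of $\psi$.

\medskip\noindent\textbf{(B) Gluing.}
Cover $V$ by finitely many open sets $V'_a\Subset V_a$, and let $\Omega$ be the union of the corresponding $\Omega_a$. For each pair $a,b$, the compact set $\overline{V'_a}\cap\overline{V'_b}$ meets only finitely many components of $V_a\cap V_b$. In each of them choose a point outside $A$. Join it to $\Omega_a$ by a path in $V_a\setminus A$, and to $\Omega_b$ by a path in $V_b\setminus A$. This is possible because $V$ is normal. Let $K$ be the union of $\bar\Omega$ and all these paths.

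Let $\psi$ be holomorphic near $K$, and let $\psi_a$ be the meromorphic extension of $\psi|_{\Omega_a}$ to $V_a$. By continuation along the paths, both $\psi_a$ and $\psi_b$ agree with $\psi$ near each chosen point. So they agree on $V'_a\cap V'_b$, and they glue to a meromorphic map on $V$. This map equals $\psi_a$ on the connected set $V_a$, and hence equals $\psi$ on $\Omega$.\qed

\begin{thebibliography}{AKMW02}

\bibitem[AKMW02]{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W\l odarczyk, Torification and factorization of birational maps, \emph{J. Amer. Math. Soc.} 15 (2002), 531--572.

\bibitem[Amb05]{Amb05} F. Ambro, The moduli b-divisor of an lc-trivial fibration, \emph{Compos. Math.} 141 (2005), 385--403.

\bibitem[Bai56]{Bai56} W. L. Baily, The decomposition theorem for V-manifolds, \emph{Amer. J. Math.} 78 (1956), 862--888.

\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, \emph{J. Amer. Math. Soc.} 23 (2010), 405--468.

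\bibitem[Ber09]{Ber09} B. Berndtsson, Curvature of vector bundles associated to holomorphic fibrations, \emph{Ann. of Math.} 169 (2009), 531--560.

\bibitem[Ber11]{Ber11} B. Berndtsson, Strict and non strict positivity of direct image bundles, \emph{Math. Z.} 269 (2011), 1201--1218.

\bibitem[Bis64]{Bis64} E. Bishop, Conditions for the analyticity of certain sets, \emph{Michigan Math. J.} 11 (1964), 289--304.

\bibitem[BKT20]{BKT20} B. Bakker, B. Klingler and J. Tsimerman, Tame topology of arithmetic quotients and algebraicity of Hodge loci, \emph{J. Amer. Math. Soc.} 33 (2020), 917--939; erratum, 36 (2023).

\bibitem[Cam04]{Cam04} F. Campana, Orbifolds, special varieties and classification theory, \emph{Ann. Inst. Fourier} 54 (2004), 499--630.

\bibitem[CGP19]{CGP} J. Cao, H. Guenancia and M. P\u aun, Variation of singular K\"ahler--Einstein metrics: Kodaira dimension zero, arXiv:1908.08087.

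\bibitem[CKS86]{CKS86} E. Cattani, A. Kaplan and W. Schmid, Degeneration of Hodge structures, \emph{Ann. of Math.} 123 (1986), 457--535.

\bibitem[CP17]{CP17} J. Cao and M. P\u aun, Kodaira dimension of algebraic fiber spaces over abelian varieties, \emph{Invent. Math.} 207 (2017), 345--387.

\bibitem[Dem92]{Dem92} J.-P. Demailly, Regularization of closed positive currents and intersection theory, \emph{J. Algebraic Geom.} 1 (1992), 361--409.

\bibitem[FF23]{FF} O. Fujino and T. Fujisawa, Variation of mixed Hodge structure and its applications, arXiv:2304.00672.

\bibitem[FG14]{FG14} O. Fujino and Y. Gongyo, On the moduli b-divisors of lc-trivial fibrations, \emph{Ann. Inst. Fourier} 64 (2014), 1721--1735.

\bibitem[FM00]{FM00} O. Fujino and S. Mori, A canonical bundle formula, \emph{J. Differential Geom.} 56 (2000), 167--188.

\bibitem[Has20]{Has20} K. Hashizume, Log Iitaka conjecture for abundant log canonical fibrations, \emph{Proc. Japan Acad. Ser. A} 96 (2020), 87--92.

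\bibitem[Hir75]{Hir75} H. Hironaka, Flattening theorem in complex-analytic geometry, \emph{Amer. J. Math.} 97 (1975), 503--547.

\bibitem[HL26]{HL26} Z. Hu and K. Liu, Good minimal models and termination with scaling for compact K\"ahler pairs, arXiv:2611.41013.

\bibitem[IM71]{IM71} V. A. Iskovskikh and Yu. I. Manin, Three-dimensional quartics and counterexamples to the L\"uroth problem, \emph{Mat. Sb.} 86 (1971), 140--166.

\bibitem[Iva92]{Iva92} S. Ivashkovich, The Hartogs-type extension theorem for meromorphic maps into compact K\"ahler manifolds, \emph{Invent. Math.} 109 (1992), 47--54.

\bibitem[Kaw85]{Kaw85} Y. Kawamata, Minimal models and the Kodaira dimension of algebraic fiber spaces, \emph{J. Reine Angew. Math.} 363 (1985), 1--46.

\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the Minimal Model Program}, Cambridge University Press, 2013.

\bibitem[Kol23]{Kol23} J. Koll\'ar, \emph{Families of Varieties of General Type}, Cambridge University Press, 2023.

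\bibitem[KP17]{KP17} S. Kov\'acs and Zs. Patakfalvi, Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension, \emph{J. Amer. Math. Soc.} 30 (2017), 959--1021.

\bibitem[NU73]{NU73} I. Nakamura and K. Ueno, An addition formula for Kodaira dimensions of analytic fibre bundles whose fibre are Moi\v sezon manifolds, \emph{J. Math. Soc. Japan} 25 (1973), 363--371.

\bibitem[OAI26a]{OAIa} OpenAI, Orbifold and logarithmic Iitaka subadditivity, preprint, September 2026, github.com/openai/math.

\bibitem[OAI26b]{OAIb} OpenAI, Logarithmic Kodaira dimension and whole-fiber variation, preprint, September 2026, github.com/openai/math.

\bibitem[OAI26c]{OAIc} OpenAI, Log abundance for compact K\"ahler spaces under logarithmic Iitaka subadditivity, preprint, October 2026, github.com/openai/math.

\bibitem[Pop08]{Pop08} D. Popovici, Regularization of currents with mass control and singular Morse inequalities, \emph{J. Differential Geom.} 80 (2008), 281--326.

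\bibitem[PX17]{PX17} Zs. Patakfalvi and C. Xu, Ampleness of the CM line bundle on the moduli space of canonically polarized varieties, \emph{Algebr. Geom.} 4 (2017), 29--39.

\bibitem[Sch73]{Sch73} W. Schmid, Variation of Hodge structure: the singularities of the period mapping, \emph{Invent. Math.} 22 (1973), 211--319.

\bibitem[Som78]{Som78} A. J. Sommese, On the rationality of the period mapping, \emph{Ann. Scuola Norm. Sup. Pisa} 5 (1978), 683--717.

\bibitem[Uen75]{Uen75} K. Ueno, \emph{Classification Theory of Algebraic Varieties and Compact Complex Spaces}, Lecture Notes in Math. 439, Springer, 1975.

\bibitem[Uen87]{Uen87} K. Ueno, On compact analytic threefolds with non-trivial Albanese tori, \emph{Math. Ann.} 278 (1987), 41--70.

\bibitem[Vie83]{Vie83} E. Viehweg, Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces, \emph{Adv. Stud. Pure Math.} 1 (1983), 329--353.

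\bibitem[Wan21]{Wan21} J. Wang, On the Iitaka conjecture $C_{n,m}$ for K\"ahler fibre spaces, \emph{Ann. Fac. Sci. Toulouse Math.} (6) 30 (2021), 813--897.

\end{thebibliography}
\end{document}
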